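\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\FN}{F_N}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PCurr}{\mathbb{P}\mathrm{Curr}}
\DeclareMathOperator{\Curr}{Curr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Hyperbolic extensions of free groups from Dirichlet domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
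We prove that a subgroup of $\Out(\FN)$ has a hyperbolic extension if and only if it acts properly discontinuously on the projectivized geodesic currents that it does not contract to zero. Equivalently, its Dirichlet domain in the space of currents meets only finitely many of its translates. The subgroup is not assumed to be irreducible, hyperbolic or finitely generated. The main step is a closing lemma, which shows that every purely atoroidal subgroup that is undistorted in Outer space is hyperbolic. We also extend generalized north-south dynamics from atoroidal automorphisms to all subgroups with hyperbolic extension.
\end{abstract}

\maketitle

\section{Introduction}

Fix a free group $\FN$ with $N\ge3$, and identify it with its group of inner automorphisms. Every subgroup $\Gamma\le\Out(\FN)$ has a preimage $E_\Gamma\le\Aut(\FN)$, which fits into an exact sequence
\[
1\longrightarrow\FN\longrightarrow E_\Gamma\longrightarrow\Gamma\longrightarrow1 .
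\]
This paper is about a question whose general study goes back to Dowdall and Taylor \cite{DT1}:
\[
\textit{For which subgroups $\Gamma$ is $E_\Gamma$ hyperbolic?}
\]

For $\Gamma=\langle\varphi\rangle$ infinite cyclic, the answer is due to Bestvina--Feighn \cite{BF} and Brinkmann \cite{Bri}: it is necessary and sufficient that $\varphi$ be \emph{atoroidal}, that is, have no nontrivial periodic conjugacy class. In general $\Gamma$ has to be \emph{purely atoroidal}, meaning that all its elements of infinite order are atoroidal. Dowdall and Taylor \cite{DT1,DT2} showed that this suffices when $\Gamma$ embeds quasi-isometrically in the free factor graph. Their extra hypothesis is not necessary. Uyanik \cite{Uya} obtained nonabelian examples that violate it by ping-pong on geodesic currents, extending \cite{BFH,KaL}. Ghosh and G\"ultepe \cite{GG} have further criteria for groups generated by high powers.

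For closed surface groups the corresponding question has a complete answer. By work of Farb--Mosher \cite{FM} and Hamenst\"adt \cite{Ha1}, the extension is hyperbolic exactly when the subgroup of the mapping class group is convex cocompact. Kent and Leininger \cite{KL} characterized those subgroups through a domain of discontinuity, as one does for Kleinian groups. We prove a theorem of this kind for free groups.

Fix a basis of $\FN$. Cyclically reduced length extends linearly to \emph{multiwords}, which are nonempty finite formal sums of nontrivial conjugacy classes, and then continuously to geodesic currents. We denote it by $|\cdot|$. Call a multiword or current $\mu$ \emph{$\Gamma$-minimal} if $|\mu|\le|\gamma\mu|$ for all $\gamma\in\Gamma$. In the space $\PCurr(\FN)$ of projectivized currents, set
\[
\Omega_\Gamma=\Big\{[\mu]:\inf_{\gamma\in\Gamma}|\gamma\mu|>0\Big\},
\qquad
D_\Gamma=\{[\mu]:\mu\text{ is $\Gamma$-minimal}\}.
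\]
The compact set $D_\Gamma\subset\Omega_\Gamma$ is the \emph{Dirichlet domain} of $\Gamma$.

\begin{theorem}\label{main}
For an arbitrary subgroup $\Gamma\le\Out(\FN)$ the following are equivalent.
\begin{enumerate}
\item The extension $E_\Gamma$ is hyperbolic.
\item The action of $\Gamma$ on $\Omega_\Gamma$ is properly discontinuous.
\item There are only finitely many $\gamma\in\Gamma$ with $\gamma D_\Gamma\cap D_\Gamma\neq\emptyset$.
\item There are only finitely many $\gamma\in\Gamma$ that take some $\Gamma$-minimal multiword to a $\Gamma$-minimal multiword.
\end{enumerate}
\end{theorem}

\begin{remark}
A subgroup is purely atoroidal exactly when, for each $\Gamma$-minimal multiword $w$, the set of $\gamma$ for which $\gamma w$ is again $\Gamma$-minimal is finite. Condition (4) asks for one finite set that serves for all $w$. So the theorem of Bestvina--Feighn and Brinkmann holds for every subgroup once two quantifiers are exchanged. We do not claim that this uniformity is automatic for non-cyclic groups.
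\end{remark}

\begin{remark}
Conditions (2)--(4) involve no metric on $\Gamma$ and no rate of growth. Finite generation of $\Gamma$, hyperbolicity of $\Gamma$ and exponential growth of conjugacy classes are all part of the conclusion.
\end{remark}

The principal difficulty is to show that $\Gamma$ is hyperbolic. It may preserve free factors and free splittings, so its actions on the usual hyperbolic graphs can have bounded orbits. We deduce hyperbolicity from the next theorem; see Definition \ref{undistorted} for the terminology.

\begin{theorem}\label{hypbase}
Let $\Gamma\le\Out(\FN)$ be finitely generated, purely atoroidal and undistorted in Outer space. Then $\Gamma$ is hyperbolic.
\end{theorem}

The closest earlier result is that of Bestvina, Bromberg, Kent and Leininger \cite{BBKL}, that undistorted purely pseudo-Anosov subgroups of mapping class groups are convex cocompact. Their proof uses subsurface projections. Ours rests on an elementary closing lemma, Proposition \ref{closing}: if a long conjugacy class shrinks at an exponential rate along two paths in $\Out(\FN)$ that start at the same point, then some conjugacy class has bounded length far out on both paths. As in Katok's closing lemma in smooth dynamics \cite{Kat}, we first find places where contraction on average is uniform, and then use recurrence.

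The implication (1)$\Rightarrow$(2) is part of the following description of the dynamics on currents.

\begin{theorem}\label{dynamics}
Suppose that $E_\Gamma$ is hyperbolic. Then there are nonempty, pairwise disjoint simplices $\Delta_\xi\subset\PCurr(\FN)$ of bounded dimension, indexed equivariantly by $\xi\in\partial\Gamma$, with the following properties.
\begin{enumerate}
\item Let $\gamma_n\to\xi$ and $\gamma_n^{-1}\to\eta$. If $U$ is a neighborhood of $\Delta_\xi$ and $K$ is a compact set disjoint from $\Delta_\eta$, then $\gamma_nK\subset U$ for all large $n$.
\item The union of the simplices is closed, and its complement is $\Omega_\Gamma$.
\item The action of $\Gamma$ on $\Omega_\Gamma$ is properly discontinuous, and $\Gamma D_\Gamma=\Omega_\Gamma$.
\end{enumerate}
\end{theorem}

For cyclic $\Gamma$, together with Brinkmann's theorem, this recovers the generalized north-south dynamics of Lustig--Uyanik \cite{LU} and Uyanik \cite{Uya}. The proof of Theorem \ref{main} also yields a version of Whitehead's algorithm \cite{Wh}.

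\begin{corollary}\label{whitehead}
Suppose that $E_\Gamma$ is hyperbolic. Then $\Gamma$ has a finite generating set with the following properties. Every multiword that is not $\Gamma$-minimal is shortened by a generator. Any two $\Gamma$-minimal multiwords in one orbit differ by a generator. Every multiword $w$ is made $\Gamma$-minimal by a product of $O(1+\log|w|)$ generators.
\end{corollary}

\section{Preliminaries}

Logarithms are taken to base $2$. An action is \emph{properly discontinuous} if, for each compact set $K$, only finitely many group elements $\gamma$ satisfy $\gamma K\cap K\ne\emptyset$.

\subsection{Lengths and geodesic currents}

A \emph{line} is a pair of distinct points of $\partial\FN$. A \emph{geodesic current} is a locally finite Borel measure on the space of lines that is invariant under $\FN$ and under exchange of endpoints. We use the following standard facts \cite{Ka2}. The group $\Out(\FN)$ acts on the cone $\Curr(\FN)$ of currents by linear homeomorphisms. Every nontrivial conjugacy class determines a counting current, equivariantly, and the positive multiples of counting currents are dense. The length $|\mu|$ is the sum, over the basis letters $a$, of the measure of the set of lines that cross the oriented edge $[1,a]$ of the Cayley tree. It is linear and continuous. The set $\{|\mu|=1\}$ is compact and homeomorphic to $\PCurr(\FN)$.

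For $x\in\Out(\FN)$ we write
\[
|\mu|_x=|x^{-1}\mu|,
\]
and likewise for multiwords and for elements of $\FN$.

For $k\ge2$ and a cyclic word $\alpha$, let $\mathbf n_k(\alpha)$ be the vector that counts the occurrences, per period, of each reduced word of length $k$ in the periodic word $\cdots\alpha\alpha\cdots$. Extend $\mathbf n_k$ additively to multiwords.

\begin{lemma}[Kapovich \cite{Ka1,Ka2}]\label{counts}
The vectors $\mathbf n_k(w)$ are exactly the nonzero integer points of a rational polyhedral cone $\mathcal C_k$ in the nonnegative orthant. For each $x\in\Out(\FN)$ and all large $k$, the length $|w|_x$ is a linear function of $\mathbf n_k(w)$ with integer coefficients.
\end{lemma}

The cone $\mathcal C_k$ consists of the circulations on the graph whose vertices and edges are the reduced words of lengths $k-1$ and $k$. The first assertion says that an integer circulation is a sum of cycles.

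\begin{lemma}\label{proper}
If $\Gamma$ is purely atoroidal, then for every $R$ there are only finitely many $\gamma\in\Gamma$ such that $|\alpha|,|\gamma\alpha|\le R$ for some nontrivial conjugacy class $\alpha$.
\end{lemma}

\begin{proof}
The stabilizer in $\Gamma$ of a nontrivial conjugacy class is a torsion group. It is finite because $\Out(\FN)$ is virtually torsion-free. There are finitely many classes of length at most $R$.
\end{proof}

\begin{definition}\label{undistorted}
A finitely generated subgroup $\Gamma$, with word metric $d$, is \emph{undistorted in Outer space} if there are a finite set $\mathcal A$ of conjugacy classes and $c>0$ such that
\[
\max_{\alpha\in\mathcal A}|\gamma\alpha|\ge c\,2^{c\,d(1,\gamma)}\qquad\text{for all }\gamma\in\Gamma.
\]
\end{definition}

By \cite{FrM}, this says that an orbit map into Outer space with the Lipschitz metric is a quasi-isometric embedding. We only use the inequality.

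\subsection{Trees along a path}\label{trees}

Let $S\subset\Out(\FN)$ be finite and symmetric. An \emph{$S$-path} is a sequence $(x_j)$, indexed by an interval of integers containing $0$, with $x_{j-1}^{-1}x_j\in S$. Fix a lift to $\Aut(\FN)$ of each element of $S$, and lift the path to a sequence $(X_j)$ whose steps are these lifts. Let $T_j$ be the Cayley tree of $\FN$ for the image of our basis under $X_j$, and let $d_j$ be its metric. All these trees have vertex set $\FN$, on which $\FN$ acts by left multiplication. The translation length of $g$ in $T_j$ is $|g|_{x_j}$. We write $[u,v]_j$ for a geodesic of $T_j$. Segments have vertices as endpoints and may be single points.

There are integers $L\ge2$ and $B\ge1$, depending only on $S$, such that whenever $|i-j|=1$:
\begin{enumerate}
\item[(L)] $d_j\le Ld_i$, and $|\mu|_{x_j}\le L|\mu|_{x_i}$ for every current $\mu$;
\item[(B)] for $u,v\in\FN\cup\partial\FN$, every vertex of $[u,v]_i$ lies within $d_j$-distance $B$ of $[u,v]_j$.
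\end{enumerate}
Property (B) is bounded cancellation \cite{Coo}. Put
\[
\beta=(2L+1)B,\qquad Q=L+4LB.
\]

\begin{lemma}\label{ladder}
Let $g\ne1$, and let $A_j$ be the vertex set of its axis in $T_j$, ordered in the direction of translation. There are nondecreasing $g$-equivariant maps $f_j\colon A_0\to A_j$, with $f_0$ the identity, such that
\[
d_j(f_i(q),f_j(q))\le2LB\qquad\text{for all $q\in A_0$ and }|i-j|=1.
\]
\end{lemma}

\begin{proof}
We work outward from $0$. Suppose that $f_i$ is defined and $j$ is the next index. Let $\pr\colon A_i\to A_j$ be nearest point projection in $T_j$. By (B) it moves points by at most $B$. If $p'\le p$ in $A_i$, then $p'$ is within $B$ of the ray $[g^{-\infty},p]_j$, and so $\pr(p')\le\pr(p)+B$. Hence $\pi(p)=\max_{p'\le p}\pr(p')$ is nondecreasing and $g$-equivariant, and $d_j(p,\pi(p))\le2B$. Set $f_j=\pi\circ f_i$, and use (L) for the bound in $d_i$.
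\end{proof}

For an interval $J=[p,q]\subset A_0$, let $J_j=[f_j(p),f_j(q)]_j$, and let $|J|_j$ be the length of $J_j$. For adjacent indices $|J|_j\le L|J|_i+4LB$. Therefore
\begin{equation}\label{lipschitz}
|J|_j+1\le Q^{|i-j|}(|J|_i+1)\qquad\text{for all }i,j.
\end{equation}

\subsection{Flaring}

The following criterion is based on the combination theorem of Mj and Sardar \cite{MS}.

\begin{theorem}[{\cite[Section 8]{DT1}}]\label{DT}
Let $\Gamma\le\Out(\FN)$ be a hyperbolic group with word metric $d$. Suppose that there are $\lambda>1$ and $M$ such that
\[
\max\{|\alpha|_{y_-},|\alpha|_{y_+}\}\ge\lambda|\alpha|_y
\]
for every conjugacy class $\alpha$ and every vertex $y$ on a geodesic from $y_-$ to $y_+$ with $d(y,y_\pm)\ge M$. Then $E_\Gamma$ is hyperbolic.
\end{theorem}

We need the converse in the following form.

\begin{proposition}\label{flaring}
Suppose that $E_\Gamma$ is hyperbolic. Then $\Gamma$ is hyperbolic. For a finite symmetric generating set $S$ there are $\lambda>1$, $M$ and $C$ such that the following hold along every geodesic $x_{-M},\dots,x_M$ of $\Gamma$.
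\begin{enumerate}
\item If $u_j,v_j\in\FN$ satisfy $d_j(u_{j-1},u_j)\le\beta$, $d_j(v_{j-1},v_j)\le\beta$ and $d_0(u_0,v_0)\ge C$, then
\[
\max_{j=\pm M}d_j(u_j,v_j)\ge\lambda\,d_0(u_0,v_0).
\]
\item Every current satisfies $\max\{|\mu|_{x_{-M}},|\mu|_{x_M}\}\ge\lambda|\mu|_{x_0}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Hyperbolicity of $\Gamma$ is a theorem of Mosher \cite{Mos}. The sequences $u_jX_j$ and $v_jX_j$ are uniformly Lipschitz lifts of the geodesic to $E_\Gamma$, and their distance in the fiber over $x_j$ is $d_j(u_j,v_j)$. So (1) is the flaring condition for the bundle $E_\Gamma\to\Gamma$, which holds by \cite[Proposition 5.8]{MS}. Apply (1) to $u_j=f_j(q)$ and $v_j=g^rf_j(q)$ with $r$ large. This gives (2) for the counting current of $g$, and density gives it in general.
\end{proof}

\section{A closing lemma}

\subsection{Transporting segments}\label{transport}

Keep the notation of Section \ref{trees}. For a segment $\sigma$ of a tree, let $\sigma^{(r)}$ be the possibly empty set of its points at distance at least $r$ from both endpoints. We use the following fact about trees.
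\begin{enumerate}
\item[($*$)] If both endpoints of $\sigma$ are within $r$ of a subtree $Y$, then $\sigma^{(r)}\subset Y$.
\end{enumerate}
Indeed, a point of $\sigma\setminus Y$ separates some endpoint of $\sigma$ from $Y$, or is itself an endpoint.

For a segment $\sigma=[u,v]_{j-1}$ of $T_{j-1}$, define its \emph{transport} to $T_j$ by
\[
\Theta\sigma=[u,v]_j^{(\beta)}.
\]
The transport of the empty set is empty. Transport commutes with the action of $\FN$. By (B) and ($*$), a line that contains $\sigma$ in $T_{j-1}$ contains $\Theta\sigma$ in $T_j$.

Now fix $g$ and maps $f_j$ as in Lemma \ref{ladder}. Call an interval $J\subset A_0$ \emph{$j$-short} if $|J|_j\le2\beta$. Subintervals of $j$-short intervals are $j$-short.

\begin{lemma}\label{sandwich}
Let $J'\subset J\subset A_0$ be intervals and let $\sigma$ be a segment with $J'_{j-1}\subset\sigma\subset J_{j-1}$. Then there is a possibly empty interval $J''$, obtained from $J'$ by removing at most two $j$-short intervals, such that $J''_j\subset\Theta\sigma\subset J_j$.
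\end{lemma}

\begin{proof}
Write $\sigma=[u,v]_{j-1}$. By (B) and Lemma \ref{ladder}, the points $u,v$ are within $d_j$-distance $B+2LB=\beta$ of $J_j$. So $\Theta\sigma\subset J_j$ by ($*$). For the same reason the endpoints of $J'_j$ are within $\beta$ of $[u,v]_j$. Hence $(J'_j)^{(\beta)}\subset[u,v]_j$ and $(J'_j)^{(2\beta)}\subset\Theta\sigma$. Take $J''=\{q\in J':f_j(q)\in(J'_j)^{(2\beta)}\}$.
\end{proof}

\subsection{Closing up}

\begin{proposition}[Closing lemma]\label{closing}
For every finite symmetric $S\subset\Out(\FN)$ and every $K\ge1$ there are positive constants $\kappa,R,\ell_0$ with the following property. Let $x_{-m},\dots,x_n$ be an $S$-path and let $g\in\FN$. Suppose that $\ell=|g|_{x_0}$ satisfies
\[
\ell\ge\ell_0,\qquad |g|_{x_{-m}},\,|g|_{x_n}\le\sqrt\ell,\qquad m+n\le K\log\ell .
\]
Then there are indices $a\le-\kappa\log\ell$ and $b\ge\kappa\log\ell$ of the path, and a nontrivial $h\in\FN$, such that
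\[
|h|_{x_a}\le R\qquad\text{and}\qquad|h|_{x_b}\le R.
\]
\end{proposition}

\begin{proof}
Throughout, $\ell$ is large in terms of $S$ and $K$. Identify $A_0$ with $\ZZ$, so that $g$ acts by adding $\ell$.

\smallskip
\noindent\textbf{Step 1: a regular scale.}
Let $P=\lfloor\frac13\log\ell\rfloor$. For $q\in\ZZ$ and integers $0\le s\le P$, put $U(q,s)=[q-2^s,q+2^s]$. Let $\tau^\pm(q,s)$ be the least $j\ge0$ for which $U(q,s)$ is $(\pm j)$-short, or $\infty$ if there is none. These functions are nondecreasing in $s$ and $\ell$-periodic in $q$.

There are at most $\sqrt\ell$ residues $q$ modulo $\ell$ with $f_n(q)\ne f_n(q+1)$, and the same is true for $f_{-m}$. So, apart from at most $4\cdot2^P\sqrt\ell\le4\ell^{5/6}$ residues $q$, both maps are constant on $U(q,P)$. For such $q$ the function $\tau=\tau^++\tau^-$ takes values in $[0,K\log\ell]$.

Set $H=\lceil200K\rceil$. Say that $q$ is \emph{regular at scale $s$} if $\tau(q,P)<\infty$ and
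\begin{equation}\label{regular}
|\tau(q,s')-\tau(q,s)|\le H|s'-s|\qquad\text{for all }0\le s'\le P.
\end{equation}
By monotonicity, $\tau^+$ and $\tau^-$ then satisfy the same inequality.

Fix $q$ with $\tau(q,P)<\infty$. Each scale at which $q$ is not regular is an endpoint of an interval on which $\tau(q,\cdot)$ increases by more than $H$ times the length of the interval. A minimal subfamily of these intervals with the same union covers no point more than twice. Its total length is therefore at most $2K(\log\ell)/H$, and it contains at most $4K(\log\ell)/H$ integers.

There are at least $(\log\ell)/10$ integers in $[P/3,2P/3]$. Averaging over them, we find one such $s$ at which the proportion of irregular residues is at most
\[
40K/H+4\ell^{-1/6}\le1/4 .
\]
Fix this $s$. From now on \emph{regular} refers to this scale. Note that $s\ge(\log\ell)/10$, so $Hs\ge m+n$.

\smallskip
\noindent\textbf{Step 2: rich blocks survive transport.}
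A \emph{block} is an interval of $2^s$ consecutive integers. It is \emph{rich} if at least half of its points are regular. Fix an integer $i_0$ with $2^{i_0}>32H$. For a rich block $I$, let $u^\pm(I)$ be the minimum of $\tau^\pm(q,s)$ over the regular points $q\in I$. Define
\[
a(I)=-\big(u^-(I)-Hi_0-1\big),\qquad b(I)=u^+(I)-Hi_0-1.
\]
Since $I\subset U(q,s)$ for every $q\in I$, the block $I$ is $(\pm u^\pm(I))$-short. By \eqref{lipschitz} we have $2^s\le Q^{u^\pm(I)}(2\beta+1)$. Thus
\begin{equation}\label{far}
a(I)\le-\kappa\log\ell,\qquad b(I)\ge\kappa\log\ell
\end{equation}
for a constant $\kappa>0$ that depends only on $S$. Again by \eqref{lipschitz},
\begin{equation}\label{Rzero}
|I|_{a(I)}\le R_0:=Q^{Hi_0+1}(2\beta+1).
\end{equation}

Starting with the segment $\sigma_{a(I)}=I_{a(I)}$, define $\sigma_j=\Theta\sigma_{j-1}$ for $j>a(I)$. Lemma \ref{sandwich} gives $\sigma_j\subset I_j$ for all these $j$. We claim that $\sigma_{b(I)}$ is nonempty.

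By repeated use of Lemma \ref{sandwich}, it is enough to show that $I$ cannot be covered by choosing two $j$-short intervals for each $j$ with $a(I)<j\le b(I)$. Consider such a $j\ge0$. There is an integer $i\ge i_0$ with
\[
u^+(I)-H(i+1)\le j<u^+(I)-Hi ,
\]
and $i<s$ because $u^+(I)\le n\le Hs$. For every regular $q\in I$, inequality \eqref{regular} gives
\[
\tau^+(q,s-i)\ge u^+(I)-Hi>j.
\]
So $U(q,s-i)$ is not contained in any $j$-short interval. If a $j$-short interval contains $q$, then $q$ must be among its first or its last $2^{s-i}$ points. Hence a $j$-short interval contains at most $2\cdot2^{s-i}$ regular points of $I$.

Each value of $i$ arises from at most $H$ values of $j\ge0$. The same argument applies to $j<0$, with $\tau^-$ in place of $\tau^+$. The chosen intervals therefore cover at most
\[
2\sum_{i\ge i_0}H\cdot2\cdot2\cdot2^{s-i}=16H\,2^{s-i_0}<2^{s-1}
\]
regular points of $I$. Since $I$ is rich, the claim follows.

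\smallskip
\noindent\textbf{Step 3: recurrence.}
Choose an integer $r$, depending only on $S$ and $K$, such that
\[
2^{r-1}>\big(H(r+1)+1\big)(2N)^{R_0+1}.
\]
For large $\ell$ we have $s+r+1\le P$. By averaging, there is an interval $W$ of $2^{s+r}$ consecutive integers in which at most a quarter of the points are irregular. Divide $W$ into $2^r$ blocks. At least $2^{r-1}$ of them are rich.

Let $W'$ be the $2^s$-neighborhood of $W$, and let $t^\pm$ be the least $j\ge0$ for which $W'$ is $(\pm j)$-short. For $q\in W$ we have $U(q,s)\subset W'\subset U(q,s+r+1)$. By \eqref{regular}, the numbers $t^\pm$ are finite, and each of our rich blocks satisfies
\begin{equation}\label{times}
t^\pm-H(r+1)\le u^\pm(I)\le t^\pm .
\end{equation}

Label each of these blocks by the index $a(I)$ and by the word that the oriented segment $I_{a(I)}$ spells in the Cayley tree $T_{a(I)}$. By \eqref{Rzero}, \eqref{times} and the choice of $r$, two distinct rich blocks $I,I'$ have the same label. Put $a=a(I)=a(I')$ and $b=b(I)$. There is then an element $h\in\FN$ with $hI_a=I'_a$.

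Let $\sigma_j$ be the transports of $I_a$, as in Step 2. By equivariance, the transports of $I'_a$ are the segments $h\sigma_j$. Hence
\[
\emptyset\ne\sigma_j\subset I_j\qquad\text{and}\qquad h\sigma_j\subset I'_j\qquad\text{for }a\le j\le b.
\]
Taking $j=0$ shows that $h\ne1$, since $I$ and $I'$ are disjoint. For $j=a$ and $j=b$, the element $h$ moves a vertex of $T_j$ by at most $|W'|_j$. By \eqref{lipschitz} and \eqref{times}, this is at most $R:=Q^{H(r+1)}R_0$. Together with \eqref{far}, this proves the proposition.
\end{proof}

\subsection{Undistorted subgroups}

We use the closing lemma to cut every long loop in a Cayley graph of $\Gamma$ into two shorter loops.

\begin{proof}[Proof of Theorem \ref{hypbase}]
Let $S$ be a finite symmetric generating set. We claim that there are $\theta\in(0,1/2)$ and $D_0$ such that, for all large $n$, each closed edge path of length $n$ in the Cayley graph has one of the following:
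\begin{enumerate}
\item[(i)] two vertices at distance at most $n/10$ that divide it into arcs of lengths $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$;
\item[(ii)] two vertices at distance at most $D_0$ that divide it into arcs of length at least $\theta n$.
\end{enumerate}

Choose vertices $x,y$ that divide the loop as in (i), and suppose that $d(x,y)>n/10$. By Definition \ref{undistorted} there is $\alpha\in\mathcal A$ with $|x^{-1}y\alpha|\ge c\,2^{cn/10}$. Let $g$ represent $y\alpha$ and put $\ell=|g|_x$. Then $|g|_y=|\alpha|$ is bounded, and for large $n$ we have $n\le K\log\ell$, with $K$ independent of the loop.

Follow the loop from $x$ in each direction up to the first vertex at which $|g|_{\,\cdot}\le\sqrt\ell$. This gives an $S$-path with $x_0=x$ to which Proposition \ref{closing} applies. By (L), the length of $g$ at both ends of this path is at least $\sqrt\ell/L$. Both ends are therefore at distance at least a fixed multiple of $\log\ell$ from $y$.

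Let $x_a,x_b$ and $h$ be given by Proposition \ref{closing}. Lemma \ref{proper} bounds $d(x_a,x_b)$ by a constant $D_0$. The arc from $x_a$ to $x_b$ through $x$ has length at least $2\kappa\log\ell$. The complementary arc contains $y$ and both ends of the path, so its length is also at least a fixed multiple of $\log\ell$. Since $\log\ell\ge n/K$, we obtain (ii).

In either case, join the two vertices by a geodesic. This divides the loop into two loops of lengths $n',n''$. There are $\delta>0$ and $n_0$ such that, for $n>n_0$,
\[
(n'/n)^2+(n''/n)^2\le1-\delta .
\]
By compactness there is $p\in(1,2)$ such that $u^p+v^p\le1$ whenever $u,v\ge0$ and $u^2+v^2\le1-\delta$. So $(n')^p+(n'')^p\le n^p$.

Take as relators all words of length at most $n_0$ that represent the identity. By induction on $n$, every loop of length $n$ has area at most $n^p$. Thus $\Gamma$ has a finite presentation with a subquadratic isoperimetric inequality. Such a group is hyperbolic \cite{Gro,Bow}.
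\end{proof}

\section{Dynamics on currents}

\begin{convention}
In this section $E_\Gamma$ is hyperbolic, and $S,\lambda,M,C$ are as in Proposition \ref{flaring}.
\end{convention}

\subsection{North-south dynamics}

Let $(x_j)$ be a geodesic in $\Gamma$. Say that a nonzero current $\mu$ \emph{stalls at $t$} if
\[
|\mu|_{x_{t+M}}>\lambda^{-1}|\mu|_{x_t}.
\]
In that case Proposition \ref{flaring}(2) and induction give
\begin{equation}\label{growth}
|\mu|_{x_{t+(i+1)M}}\ge\lambda|\mu|_{x_{t+iM}}\qquad(i\ge1),
\end{equation}
for as long as the geodesic continues. So along a ray there are two possibilities. Either $\mu$ never stalls and its length decays exponentially, or its length grows exponentially.

For $\xi\in\partial\Gamma$, let $\Delta_\xi$ be the set of $[\mu]$ whose length is bounded along a geodesic ray to $\xi$. By (L), the choice of ray does not matter. It follows that $\gamma\Delta_\xi=\Delta_{\gamma\xi}$.

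\begin{lemma}\label{limit}
Let $\rho_n$ be geodesics from $1$ to $y_n$ that converge to a ray toward $\eta$. Let $\mu_n\to\mu\ne0$, where $[\mu]\notin\Delta_\eta$. Then $|\mu_n|_{y_n}\to\infty$, and for large $n$ every vertex $z$ of $\rho_n$ satisfies $|\mu_n|_z\le L^{2M}|\mu_n|_{y_n}$.
\end{lemma}

\begin{proof}
The current $\mu$ stalls at some $t$ along the limiting ray. For large $n$, so does $\mu_n$ along $\rho_n$. Now \eqref{growth} and (L) give the first assertion, and they give the second for vertices beyond time $t+M$. At the earlier vertices the length of $\mu_n$ is bounded independently of $n$.
\end{proof}

\subsection{Finite dimensionality}

\begin{proposition}\label{simplex}
The sets $\Delta_\xi$ have uniformly bounded dimension. Each nonempty one is a simplex.
\end{proposition}

\begin{proof}
Fix a ray $(x_j)_{j\ge0}$ to $\xi$ and the corresponding trees $T_j$. Let $V$ be the linear span of the currents representing points of $\Delta_\xi$, and let $\mathcal L$ be the union of their supports.

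Choose $C_1\ge C$ so large that $M$ successive transports of any segment of length at least $C_1$ leave a nondegenerate segment. We first show that if $t\ge M$ and $[u,v]_t$ lies on a line of $\mathcal L$, then
\begin{equation}\label{leaf}
d_t(u,v)\le\max\{C_1,\ \lambda^{-1}d_{t-M}(u,v)\}.
\end{equation}
Suppose not. For $j\le t$ put $u_j=u$ and $v_j=v$. For $j>t$ let $u_j,v_j$ be the endpoints of the successive transports of $[u,v]_t$. Apply Proposition \ref{flaring}(1) at the times $t,t+M,t+2M,\dots$ in turn. It shows that $d_j(u_j,v_j)$ is multiplied by at least $\lambda$ every $M$ steps, so that all the transports are nondegenerate.

Consequently, for each $j\ge t$, all lines containing $[u,v]_t$ cross a common edge of $T_j$. If $[\mu]\in\Delta_\xi$, this open set of lines has $\mu$-measure at most $2|\mu|_{x_j}$, which tends to $0$. So the set misses $\mathcal L$. This contradiction proves \eqref{leaf}.

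Say that $\nu\in V$ \emph{vanishes to order $k$ at time $t$} if it gives measure zero to the set of lines containing $\sigma$, for every segment $\sigma$ of $T_t$ of length $k$. By additivity the same then holds for shorter nondegenerate segments. We claim that there is $k_0$, independent of $\xi$, such that for $k\ge k_0$ and $t\ge M$, vanishing to order $k$ at time $t$ implies vanishing to order $k+1$ at time $t-M$.

The lines through a vertex $p$ of $T_{t-M}$ form a compact open set. Hence there is $B'\ge1$ such that each of them meets the $d_t$-ball of radius $B'$ about $p$, and such that membership in the set is determined by the intersection with that ball. The constant $B'$ is uniform, by equivariance and because there are finitely many words of length $M$ in $S$.

Let $[p,q]_{t-M}$ have length $k+1$. We may assume that it lies on a line of $\mathcal L$. In $T_t$ that line contains vertices $u,v$ within $B'$ of $p,q$, and $d_{t-M}(u,v)\le k+1+2L^MB'$. Let $Y$ be the $B'$-neighborhood of $[p,q]_t$ in $T_t$. By \eqref{leaf} its diameter is at most
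\[
\max\{C_1,\ \lambda^{-1}(k+1+2L^MB')\}+4B',
\]
which is at most $k$ once $k$ is large. Whether a line contains $[p,q]_{t-M}$ depends only on its intersection with $Y$. So the set of such lines is a finite disjoint union of sets, each consisting of all lines that contain a given segment joining two leaves of $Y$. This proves the claim.

Suppose that $V$ has a finite dimensional subspace $V'$ whose dimension exceeds the number of reduced words of length $k_0$. For each $i$, some nonzero element of $V'$ vanishes to order $k_0$ at time $iM$, and hence to order $k_0+i$ at time $0$. The subspaces of $V'$ defined by the latter conditions decrease with $i$, so they have a common nonzero element. This element vanishes on every cylinder, which is absurd. Thus $\dim V$ is uniformly bounded.

Finally, the cone over $\Delta_\xi$ is closed, because not stalling is a closed condition. It is also closed under sums and under passage to smaller currents. It is therefore a lattice in the order that it defines, and a closed lattice cone of finite dimension is simplicial.
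\end{proof}

\begin{proof}[Proof of Theorem \ref{dynamics}]
If $[\mu]\in\Delta_\xi\cap\Delta_\eta$ with $\xi\ne\eta$, then $\mu$ stalls in neither direction along a geodesic from $\xi$ to $\eta$. This gives $|\mu|_{x_M}\le\lambda^{-1}|\mu|_{x_0}\le\lambda^{-2}|\mu|_{x_M}$, which is impossible. So the sets $\Delta_\xi$ are disjoint.

For (1), take currents $\mu_n$ of length one with $[\mu_n]\in K$. Pass to a subsequence on which $\mu_n\to\mu$ and $\gamma_n\mu_n/|\gamma_n\mu_n|\to\nu$. We must show that $[\nu]\in\Delta_\xi$. Let $\rho_n$ be a geodesic from $1$ to $\gamma_n^{-1}$. We may assume that $\rho_n$ converges to a ray toward $\eta$, and that $\gamma_n\rho_n$, traversed backward, converges to a ray toward $\xi$. By Lemma \ref{limit}, for large $n$ and all $z\in\rho_n$,
\[
|\gamma_n\mu_n|_{\gamma_nz}=|\mu_n|_z\le L^{2M}|\mu_n|_{\gamma_n^{-1}}=L^{2M}|\gamma_n\mu_n|.
\]
So the length of $\nu$ is bounded along the second ray, as required.

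A counting current has length at least one everywhere, so it lies in no $\Delta_\eta$. Applying (1) to it shows that every $\Delta_\xi$ is nonempty. By Proposition \ref{simplex} these sets are simplices of bounded dimension.

Their union $\Lambda$ is closed, because the rays from $1$ form a compact set and not stalling is a closed condition. It is clearly disjoint from $\Omega_\Gamma$. If $[\mu]\notin\Lambda$, then Lemma \ref{limit} shows that $|\mu|_y\to\infty$ as $y$ leaves every finite subset of $\Gamma$. Thus $|\mu|_y$ attains a positive minimum, and $[\mu]\in\Gamma D_\Gamma\subset\Omega_\Gamma$. This proves (2) and the second half of (3).

Any infinite sequence of distinct elements of $\Gamma$ has a subsequence as in (1). This subsequence moves every compact subset of $\Omega_\Gamma$ into arbitrarily small neighborhoods of $\Lambda$. Hence the action on $\Omega_\Gamma$ is properly discontinuous.
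\end{proof}

\section{Hyperbolic extensions of free groups}

It remains to pass from condition (4) of Theorem \ref{main} to hyperbolicity. The paths that we use are discrete analogues of Kerckhoff's lines of minima \cite{Ker}, which were studied in Outer space by Hamenst\"adt \cite{Ha2}.

\begin{convention}
Until the proof of Theorem \ref{main}, we assume that the set
\[
S=\{\gamma\in\Gamma:\ w\text{ and }\gamma w\text{ are both $\Gamma$-minimal for some multiword }w\}
\]
is finite. It is symmetric and contains $1$.
\end{convention}

For a multiword $w$, or a positive rational multiple of one, let $\Min(w)$ be the set of $x\in\Gamma$ that minimize $|w|_x$. It is nonempty because lengths of multiwords are positive integers. By the definition of $S$,
\begin{equation}\label{adjacent}
x^{-1}x'\in S\qquad\text{for all }x,x'\in\Min(w).
\end{equation}
In particular $\Min(w)$ is finite. The stabilizer of $w$ in $\Gamma$ acts freely on this set, so $\Gamma$ is purely atoroidal.

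\begin{lemma}\label{lines}
Let $w$ be a multiword, $x\in\Min(w)$ and $y\in\Gamma$. There are a multiword $w'$ and an $S$-path $x=x_0,x_1,\dots,x_{r+1}=y$, with $r\ge1$, such that:
\begin{enumerate}
\item $|w|_{x_0}=|w|_{x_1}<\dots<|w|_{x_r}\le|w|_{x_{r+1}}$;
\item $|w'|_{x_i}$ is nonincreasing in $i$;
\item for each $i\le r$ there is a rational $t_i\ge0$ with $x_i\in\Min(w+t_iw')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $w'=yx^{-1}w$, so that $y\in\Min(w')$. Consider the convex hull of
\[
\{(|w|_z,|w'|_z):z\in\Gamma\}+[0,\infty)^2 .
\]
The points involved have positive integer coordinates. So the boundary of the hull consists of a vertical ray, finitely many edges of negative rational slope, and a horizontal ray. Let $x_1,\dots,x_r$ realize its vertices from left to right. The point given by $x$ lies on the vertical ray, and the point given by $y$ lies on the horizontal ray. Properties (1)--(3) follow. Consecutive terms of the sequence lie on a common side, so they minimize a common nonzero combination of $w$ and $w'$ with nonnegative integer coefficients. By \eqref{adjacent}, the sequence is an $S$-path.
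\end{proof}

It follows that $S$ generates $\Gamma$. Let $d$ be the corresponding word metric. The lemma also shows that
\begin{equation}\label{local}
y\notin\Min(w)\quad\Longrightarrow\quad|w|_z<|w|_y\ \text{ for some $z$ with }d(y,z)\le2.
\end{equation}
Indeed, take $z=x_r$ if $|w|_{x_r}<|w|_y$. Otherwise $r\ge2$, and we take $z=x_{r-1}$.

Condition (4) concerns exact minima only. The next lemma turns it into a definite gap.

\begin{lemma}\label{gap}
There is $\epsilon>0$ such that $|w|_z\ge(1+\epsilon)|w|_x$ for every multiword $w$, every $x\in\Min(w)$ and every $z\in\Gamma$ with $d(x,z)=2$.
\end{lemma}

\begin{proof}
We may assume that $x=1$. Choose $k$ as in Lemma \ref{counts} for all the elements $u$ with $d(1,u)\le2$. The finitely many inequalities $|w|\le|w|_u$ define a rational polyhedral subcone of $\mathcal C_k$. By \eqref{local}, a multiword $w$ is $\Gamma$-minimal if and only if $\mathbf n_k(w)$ lies in this subcone.

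The subcone is generated by finitely many nonzero integer vectors. These have the form $\mathbf n_k(w_1),\dots,\mathbf n_k(w_p)$, where each $w_i$ is a $\Gamma$-minimal multiword. If $d(1,z)=2$, then $|w_i|_z>|w_i|$ by \eqref{adjacent}. There are finitely many pairs $(i,z)$, so one $\epsilon$ works for all of them. By linearity it works on the whole subcone.
\end{proof}

\begin{proposition}\label{ascent}
Let $w$ be a multiword, $x\in\Min(w)$ and $y\in\Gamma$. There is a sequence $x=z_0,\dots,z_p$ with $d(z_i,z_{i+1})=2$ and $d(z_p,y)\le1$ such that
\[
|w|_{z_{i+1}}\ge(1+\epsilon)|w|_{z_i}\quad(0\le i<p),\qquad|w|_y\ge|w|_{z_p}.
\]
These sequences are uniform quasi-geodesics, and
\begin{equation}\label{exponential}
|w|_y\ge(1+\epsilon)^{(d(x,y)-1)/2}|w|_x .
\end{equation}
\end{proposition}

\begin{proof}
Take the path of Lemma \ref{lines}. Let $z_0=x$, and let $z_{i+1}$ be the first later point of the path at distance $2$ from $z_i$. Stop when there is no such point. Then $d(z_p,y)\le1$ and $|w|_y\ge|w|_{z_p}$.

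Suppose that $z_i=x_a$ and $z_{i+1}=x_b$, so that $a<b$ and $a\le r$. Lemma \ref{gap}, applied to a multiple of $w+t_aw'$, gives
\[
|w|_{x_b}+t_a|w'|_{x_b}\ge(1+\epsilon)\big(|w|_{x_a}+t_a|w'|_{x_a}\big).
\]
Since $|w'|_{x_b}\le|w'|_{x_a}$, we obtain $|w|_{x_b}\ge(1+\epsilon)|w|_{x_a}$. Inequality \eqref{exponential} follows because $d(x,y)\le2p+1$. Finally, (L) gives $(1+\epsilon)^{|i-j|}\le L^{d(z_i,z_j)}$, so the sequence is a quasi-geodesic with uniform constants.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{dynamics} gives (1)$\Rightarrow$(2). Since $D_\Gamma$ is a compact subset of $\Omega_\Gamma$, we have (2)$\Rightarrow$(3). Applying (3) to sums of counting currents gives (4).

Assume (4). We have seen that $\Gamma$ is finitely generated and purely atoroidal. Apply \eqref{exponential} to a $\Gamma$-minimal conjugacy class, with $x=1$ and $y=\gamma^{-1}$. This shows that $\Gamma$ is undistorted in Outer space. By Theorem \ref{hypbase}, $\Gamma$ is hyperbolic.

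We verify the hypothesis of Theorem \ref{DT}. Let $\alpha$ be a nontrivial conjugacy class, let $x\in\Min(\alpha)$, and let $y$ lie on a geodesic from $y_-$ to $y_+$ with $d(y,y_\pm)\ge M$. Proposition \ref{ascent} provides uniform quasi-geodesics from $x$ to $y_-$ and to $y_+$. By thinness of triangles and stability of quasi-geodesics, $y$ lies within a uniform distance $\delta$ of a point $z_i$ on one of them, say the one to $y_+$. Then $M-\delta\le d(z_i,y_+)\le2(p-i)+1$. Therefore
\[
|\alpha|_{y_+}\ge(1+\epsilon)^{(M-\delta-1)/2}|\alpha|_{z_i}\ge(1+\epsilon)^{(M-\delta-1)/2}L^{-\delta}|\alpha|_y .
\]
For large $M$, independent of $\alpha$ and of the geodesic, the right side is at least $2|\alpha|_y$. Hence $E_\Gamma$ is hyperbolic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{whitehead}]
By Theorem \ref{main}, the set $S$ above is finite. Use $S^2$ as the generating set. The three assertions follow from \eqref{local}, \eqref{adjacent} and \eqref{exponential}, respectively.
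\end{proof}

\end{document}
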